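\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dg}{^{\circ}}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\conv}{conv}

\title{Decomposing Coverings by Translates of a Convex Body:\\ A Characterization and a Universal Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a planar convex body $P$, let $\kappa(P)$ be the size of a smallest subset of $P$ that meets at least one line in every pair of parallel supporting lines. We show that if $\kappa(P)$ is finite, then a $k$-fold covering by translates of $P$ with $k\ge\alpha\kappa(P)$ decomposes into $k/\alpha$ covers, where $\alpha$ is an absolute constant. If $\kappa(P)$ is infinite, no multiplicity guarantees even two covers. This characterizes the cover-decomposable convex bodies, which turn out to include the semidisk. For convex $n$-gons, the multiplicity needed for $t\ge2$ covers is $\Theta(t+n)$ in the worst case. The previous bound, due to Gibson and Varadarajan, was $t$ times a factor that is exponential in $n$ and also depends on the shape of the polygon. These results answer two questions of Pach and P\'alv\"olgyi, and they extend to the sensor cover problem with non-uniform durations.
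\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $P$ be a convex body, that is, a compact convex set in the plane with non-empty interior. Write $m_t(P)$ for the least $k$ with the following property: every finite collection of translates of $P$ can be partitioned into $t$ sub-collections, each covering all points that lie in at least $k$ members of the collection. Collections may contain repeated translates. The body is \emph{cover-decomposable} if $m_2(P)$ is finite. In 1980, Pach \cite{pach80} conjectured that all planar convex sets are cover-decomposable.

The conjecture was proved for centrally symmetric convex polygons by Pach \cite{pach86}, for triangles by Tardos and T\'oth \cite{tt07}, and for all convex polygons by P\'alv\"olgyi and T\'oth \cite{pt10}. As for the growth in $t$, Pach and T\'oth \cite{pt09} gave a quadratic bound for centrally symmetric polygons, and Aloupis et al.\ \cite{acclor10} made it linear. Gibson and Varadarajan \cite{gv09} then proved $m_t(P)\le\alpha(P)\,t$ for every convex polygon. To our knowledge this is still the best general bound; see \cite{survey} for a recent survey. For an $n$-gon their proof gives $\alpha(P)=\beta\cdot n^{\Theta(n)}$. Here $\beta$ counts the cells met by $P$ in a grid that is finer than its shortest side, and it is unbounded already for quadrilaterals.

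Pach and P\'alv\"olgyi \cite{pp16} disproved the conjecture. Their construction works for the disk, and for every body that has positive curvature at the contact points of two parallel supporting lines. They posed two questions about the remaining cases.
\begin{enumerate}
\item Is the multiplicity needed to split a covering by translates of a convex $n$-gon bounded by a function of $n$ alone \cite[Section 1]{pp16}? They point out that this is open for $n=4$.
\item Is the semidisk cover-decomposable \cite[Problem 9.1]{pp16}?
\end{enumerate}
We are not aware of an earlier answer to either question, or of any convex body other than a polygon that was known to be cover-decomposable. A weaker property holds for all convex bodies: Dam\'asdi and P\'alv\"olgyi \cite{dp22} showed that the translates can be $3$-colored so that every point covered sufficiently often sees two colors.

\subsection{Sensor Cover}

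In the \emph{sensor cover problem} of Buchsbaum et al.\ \cite{bej07}, there is a finite universe and a finite set of sensors. Each sensor $s$ has a range and a positive integer duration $d(s)$. A \emph{schedule} gives start times to some of the sensors, and a sensor is \emph{active} during the $d(s)$ consecutive time steps that begin at its start time. The \emph{duration} of the schedule is the largest $\tau$ such that the active sensors cover the universe at each of the times $1,\dots,\tau$. The \emph{load} of a point is the total duration of the sensors covering it. The least load of a point of the universe is the load of the instance, and no schedule lasts longer than this. For unit durations, a schedule is a decomposition into covers.

\paragraph{Restricted Strip Cover (RSC).} This is the case where the universe lies on a line and the ranges are intervals. We use the following result as a subroutine.

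\begin{theorem}[Gibson and Varadarajan {\cite[Section 4 and Appendix A]{gv09}}]
\label{thm:rsc}
For an instance of RSC with load $L$, a schedule of duration at least $L/5$ can be computed in polynomial time.
\end{theorem}

For unit durations, one can instead use the classical fact that an $L$-fold covering by intervals splits into $L$ covers.

\paragraph{Planar Sensor Cover.} Here the ranges are translates of one convex body $P$. For polygons, \cite{gv09} gives a schedule whose duration is a constant fraction of the load. The constant again depends on the shape of $P$ and on its number of sides.

\subsection{Our Contributions}

\paragraph{Decomposing Multiple Coverings.}
Call $V\subseteq P$ a \emph{corner set} if, of every two distinct parallel supporting lines of $P$, at least one contains a point of $V$. Let $\kappa(P)$ be the least size of a corner set, with $\kappa(P)=\infty$ if there is no finite one. An $n$-gon has $\kappa\le n$, the semidisk has $\kappa=2$, the Reuleaux triangle has $\kappa\le3$, and the disk has $\kappa=\infty$.

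\begin{theorem}
\label{thm:main}
There is an absolute constant $\alpha$ such that the following holds for every convex body $P$ with $\kappa(P)<\infty$ and every $k\ge\alpha\kappa(P)$. Any finite collection of translates of $P$ can be partitioned into at least $k/\alpha$ sub-collections, each covering all points that lie in at least $k$ members of the collection. For a fixed polygon $P$, the partition can be found in polynomial time.
\end{theorem}

The finiteness of $\kappa(P)$ is necessary, and for $n$-gons the threshold on $k$ has the right order.

\begin{theorem}
\label{thm:lower}
(a) If $\kappa(P)=\infty$, then $m_2(P)=\infty$.\\
(b) For all $m\ge1$ and $n\ge4m$ there is a convex $n$-gon $P$ with $m_2(P)>m$.
\end{theorem}

Together with the trivial bound $m_t(P)\ge t$, the two theorems give the following.

\begin{corollary}
\label{cor:main}
A convex body $P$ is cover-decomposable if and only if $\kappa(P)<\infty$, and in that case $m_t(P)\le\alpha\max\{t,\kappa(P)\}$. For $t\ge2$, the maximum of $m_t(P)$ over all convex $n$-gons is $\Theta(t+n)$.
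\end{corollary}

Appendix \ref{app:plane} shows that the corollary also holds for coverings of the whole plane by translates of the interior of $P$, which is the setting of \cite{pp16}. So both questions above have a positive answer.\footnote{The negative result of \cite{pp16} is restated in \cite{dp22} with strict convexity near the two contact points in place of positive curvature. That wording has to be read as excluding contact points that are corners, as the Reuleaux triangle shows.} Our proof gives
\[
\alpha=20\cdot41^2\cdot160^{19}.
\]
We have not tried to reduce this value, and it is no improvement for a particular small polygon such as the triangle. The point is that one constant serves all bodies.

Several parts of the proof come from earlier work. Dualizing and cutting the plane into cells goes back to Pach \cite{pach86}. Cutting the boundary into a few arcs whose translates behave like pseudolines is an idea of Dam\'asdi and P\'alv\"olgyi \cite{dp22}. For a single arc and unit durations, a linear bound is known \cite{sy12,kp19}; we handle this case by a reduction to intervals, as was done for wedges in \cite{acclor10,gv09}. Sharing the points among several families, two families at a time, follows P\'alv\"olgyi and T\'oth \cite{pt10}.

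The new step is Lemma \ref{lem:share}, which shares the points between the families of two opposite arcs. It loses an absolute constant factor and an \emph{additive} term $O(\kappa)$, whatever the lengths of the sides. (Upward and downward ranges are also treated together by Planken and Ueckerdt \cite{pu23}, in the case of bottomless and topless rectangles.) Theorem \ref{thm:lower} adapts a hypergraph of P\'alv\"olgyi \cite{pal10} and its realization by disks in \cite{pp16}. We add two observations: a one-sided condition can replace curvature, and each level of the construction needs only two boundary points.

\paragraph{Planar Sensor Cover.}
We carry out the whole argument with durations, and obtain the following.

\begin{theorem}
\label{thm:sensor}
Consider an instance of planar sensor cover with $\kappa=\kappa(P)<\infty$, load $L$, and largest sensor duration $D$.\\
(a) If $L\ge\alpha\kappa D$, there is a schedule of duration at least $L/\alpha$.\\
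(b) There is always a schedule of duration at least $L/(\alpha\kappa)$.\\
For a fixed polygon $P$, these schedules can be found in polynomial time.
\end{theorem}

For $n$-gons, part (b) gives duration $\Omega(L/n)$, and by Theorem \ref{thm:lower}(b) this is the best possible guarantee in terms of $L$ and $n$.

\paragraph{Organization of the Paper.}
Section \ref{sec:prelims} reduces the problem to twenty families of sets and treats a single family. Section \ref{sec:algorithm} proves the sharing lemma and derives Theorems \ref{thm:main} and \ref{thm:sensor}. Section \ref{sec:lower} proves Theorem \ref{thm:lower}.

\section{Decomposing Coverings: Preliminaries}
\label{sec:prelims}

Our first goal is Theorem \ref{thm:sensor}(a), which we prove in dual form. Let $K=-P$, so that $\kappa(K)=\kappa$. A point $u$ lies in $P+q$ exactly when $q$ lies in $K+u$. We replace the sensor with range $P+q$ by the point $q$, which inherits its duration $d(q)$, and we call the resulting point set $S$. We replace each point $u$ of the universe by the \emph{target} $K+u$. The \emph{load} of a set of points is the sum of their durations. Every target contains points of $S$ with load at least $L$. A schedule \emph{serves} a set for $\tau$ steps if the set contains an active point at each of the times $1,\dots,\tau$.

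\paragraph{Bodies to Polygons.}
Let $V$ be a corner set of $K$ of size $\kappa$. Take the convex hull of $V$, of three non-collinear points of $K$, and of the vectors $q-u$ for all $q\in S$ and all targets $K+u$ containing $q$. This polygon lies in $K$, so it has the same incidences with $S$ as $K$ does. A supporting line of $K$ through a point of $V$ also supports the polygon, so $V$ remains a corner set.

We may therefore assume that $K$ is a polygon, possibly with very many sides. We may also assume that $V$ consists of at most $\kappa$ vertices: a point inside a side can be moved to an end of that side, and an interior point can be dropped.

After enlarging $K$ slightly, no point of $S$ lies on the boundary of a target. By John's theorem \cite{john48}, after an affine map $K$ contains the unit disk about the origin and is contained in the disk of radius $2$ about the origin. Finally we perturb $S$, keeping all incidences, to obtain two properties. No point of $S$ lies on a line through a side of a target. The points of $S$ have distinct $x$-coordinates in each of the finitely many coordinate systems used in Lemma \ref{lem:cells} below; these systems depend only on $K$.

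\paragraph{Polygons to Compatible Families.}
Let $Y$ be a finite point set, and fix a Cartesian coordinate system. A family $\F$ of subsets of $Y$ is an \emph{upper family} with \emph{profile} $f$ if $f\colon\R\to\R$ is convex and piecewise linear, and each $U\in\F$ is given as
\[
U=\{q\in Y:\ y(q)\ge f(x(q)-a_U)+b_U\}
\]
for some reals $a_U,b_U$. A \emph{lower family} is defined in the same way, with a concave profile and the inequality reversed. Two families $\F$ and $\G$ are \emph{compatible} if one of the following holds in some coordinate system in which the points of $Y$ have distinct $x$-coordinates.
\begin{enumerate}
\item[(C1)] $\F\cup\G$ is an upper family.
\item[(C2)] $\F$ is an upper family with profile $f$, $\G$ is a lower family with profile $g$, and there is a set $T$ of at most $2\kappa+2$ reals such that no component of $\R\setminus T$ contains both a slope of $f$ and a slope of $g$.
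\end{enumerate}
The relation is symmetric, as a half-turn of the coordinate system shows. It is preserved when we discard members, and when we restrict all members to a subset of $Y$.

Partition the plane into half-open square \emph{cells} of side $1/10$. Each target meets at most $41^2$ cells.

\begin{lemma}
\label{lem:cells}
Let $Q$ be a cell and $Y=S\cap Q$. The sets $Y\cap(K+u)$, where $K+u$ is a target, can be distributed among twenty pairwise compatible families $\F_1,\dots,\F_{20}$.
\end{lemma}

\begin{proof}
For an open sector $\Sigma$ with apex at the origin, let $R(\Sigma)$ be the intersection of the halfplanes that define those sides of $K$ which meet $\Sigma$. Then
\begin{equation}
\label{eq:sector}
K\cap\Sigma=R(\Sigma)\cap\Sigma ,
\end{equation}
because the segment from the origin to a point of $\Sigma\setminus K$ leaves $K$ through such a side. Also, if $z$ lies on a side with outer unit normal $\nu$, then $\langle\nu,z\rangle\ge1$ and $|z|\le2$. So the angle between $z$ and $\nu$ is at most $60\dg$.

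For $1\le i\le 20$, let $\Sigma_i$ be the open sector of polar angles between $18i$ and $18i+36$ degrees. Consider a target $K+u$. If it contains $Q$ or misses $Q$, we put its set into $\F_1$. This does no harm, since $Y$ and $\emptyset$ can be cut out with any profile. Otherwise $Q-u$ contains a boundary point $z$ of $K$. Since $|z|\ge1$ and $Q$ has diameter $\sqrt2/10<\sin9\dg$, every point of $Q-u$ makes an angle of less than $9\dg$ with $z$. Hence $Q-u\subseteq\Sigma_i$ for some $i$, and we put the set into $\F_i$. To check that $\F_i$ and $\F_j$ are compatible, we consider two cases.

\medskip
\noindent{\bf Case 1:} $\Sigma_i$ and $\Sigma_j$ overlap.

Their union $\Sigma$ is an open sector of angle $54\dg$. Let the negative $y$-axis bisect it. The outer normals of $R(\Sigma)$ are within $27\dg+60\dg<90\dg$ of this axis, so $R(\Sigma)$ is the region above a convex piecewise linear function. By \eqref{eq:sector}, the members of both families are cut out by translates of $R(\Sigma)$. This is (C1).

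\medskip
\noindent{\bf Case 2:} $\Sigma_i$ and $\Sigma_j$ are disjoint.

For a boundary point of $K$ that is not a vertex and has polar angle $\theta\in\R$, measure the angle of its outer normal by a real number within $60\dg$ of $\theta$. By convexity this is a non-decreasing function of $\theta$, and it grows by $360\dg$ in a full turn. So the normals of $R(\Sigma_i)$ and of $R(\Sigma_j)$ have their angles in intervals $[\phi_1,\psi_1]$ and $[\phi_2,\psi_2]$, each of length at most $156\dg$, with $\psi_1\le\phi_2$ and $\psi_2\le\phi_1+360\dg$. For $\gamma=\max\{\psi_1,\psi_2-180\dg\}$, these inequalities give
\[
[\phi_1,\psi_1]\subseteq[\gamma-180\dg,\gamma],\qquad [\phi_2,\psi_2]\subseteq[\gamma,\gamma+180\dg].
\]
Take the direction $\gamma$ as the positive $x$-axis. Then $R(\Sigma_i)$ is defined by lower sides of $K$ and at most one vertical side, while $R(\Sigma_j)$ is defined by upper sides and at most one vertical side.

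If $R(\Sigma_i)$ has a vertical bounding line, tilt it slightly so that the region lies above it. Likewise, tilt a vertical bounding line of $R(\Sigma_j)$ so that this region lies below it. By general position, a small enough tilt changes none of our finitely many sets. Now $\F_i$ is an upper family with some profile $f$, and $\F_j$ is a lower family with some profile $g$.

Let $T$ consist of the slopes of the tilted lines and of the non-vertical sides of $K$ incident to $V$. Then $|T|\le2\kappa+2$. Let $C$ be a component of $\R\setminus T$ and let $\sigma\in C$. One of the two supporting lines of $K$ with slope $\sigma$ contains some $v\in V$. Suppose that it is the lower one. As its slope varies, the lower supporting line can leave $v$ only at the slope of a side incident to $v$. So it contains $v$ for all slopes in $C$. A lower side with slope in $C$ would therefore be incident to $v$, contrary to $C\cap T=\emptyset$. Thus $f$ has no slope in $C$. If instead $v$ is on the upper line, the same argument shows that $g$ has no slope in $C$. This is (C2).
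\end{proof}

\subsection{Scheduling One Family}
\label{sec:one}

Let $\F$ be an upper family with profile $f$ in which every member has load at least $M>0$. For $U\in\F$ and $q\in Y$, define the \emph{height}
\[
h_U(q)=y(q)-f(x(q)-a_U)-b_U ,
\]
so that $q\in U$ exactly when $h_U(q)\ge0$. List the points of $U$ by decreasing height, breaking ties arbitrarily. Let $\core(U)$ be the shortest initial part of the list with load at least $M/2$. Also fix a weighted median $\mu_U$ of the $x$-coordinates in $U$. Thus the points of $U$ with $x\le\mu_U$ have load at least $M/2$, and so do those with $x\ge\mu_U$.

\begin{lemma}
\label{lem:cross}
Let $U,W\in\F$ and $q\in\core(W)\setminus U$. If $a_W\ge a_U$, then $x(q)>\mu_U$. If $a_W\le a_U$, then $x(q)<\mu_U$.
\end{lemma}

\begin{proof}
The two statements are mirror images, so assume that $a_W\ge a_U$. Since $f$ is convex, the difference $h_W-h_U=f(x-a_U)-f(x-a_W)+b_U-b_W$ is a non-decreasing function of $x$. Hence every $p\in U$ with $x(p)\ge x(q)$ satisfies
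\[
h_W(p)-h_W(q)\ \ge\ h_U(p)-h_U(q)\ >\ 0 .
\]
All these points belong to $W$ and precede $q$ in its list. As $q\in\core(W)$, their load is less than $M/2$. It follows that $x(q)>\mu_U$.
\end{proof}

\begin{lemma}
\label{lem:one}
There is a schedule of $Y$ that serves every member of $\F$ for at least $M/10$ steps.
\end{lemma}

\begin{proof}
For each point $q$ that lies in some core, let $I(q)$ be the smallest interval containing $\{a_W: q\in\core(W)\}$. If $a_U\in I(q)$, then $q\in U$, since otherwise Lemma \ref{lem:cross} gives both $x(q)>\mu_U$ and $x(q)<\mu_U$. Consider the RSC instance with universe $\{a_U:U\in\F\}$, ranges $I(q)$, and durations $d(q)$. Its load is at least $M/2$, because $a_U\in I(q)$ for all $q\in\core(U)$. Now apply Theorem \ref{thm:rsc}.
\end{proof}

For a lower family, we define cores and medians after reflecting in the $x$-axis, and both lemmas carry over.

\section{Decomposing Coverings: Algorithm}
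\label{sec:algorithm}

By Lemma \ref{lem:one}, it is enough to give each of the twenty families its own share of the points. The following key lemma does this for two families. Recall that all durations are at most $D$.

\begin{lemma}
\label{lem:share}
Let $\F$ and $\G$ be compatible families of subsets of $Y$ whose members all have load at least $M$, where $M\ge3200\,\kappa D$. Then $Y$ can be colored red and blue so that every member of $\F$ has red load at least $M/160$ and every member of $\G$ has blue load at least $M/160$.
\end{lemma}

\begin{proof}
We treat the two kinds of compatibility separately.

\medskip
\noindent{\bf Case 1:} (C1) holds.

Lemma \ref{lem:one} gives a schedule that serves all members of $\F\cup\G$ for $\tau\ge M/10$ steps. Color a point red if it starts by time $\lfloor\tau/2\rfloor$, and blue otherwise. Only red points are active up to time $\lfloor\tau/2\rfloor$, and only blue points are active from time $\lfloor\tau/2\rfloor+D$ on. So every member has load at least $M/20-D\ge M/160$ in each color.

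\medskip
\noindent{\bf Case 2:} (C2) holds.

By a \emph{class} we mean a one-element subset of $T$ or a component of $\R\setminus T$. The $2|T|+1$ classes are intervals that partition $\R$, and we order them from left to right. For each $r\ge0$ with $2^r\le D$, let $Y_r$ be the set of points with $2^r\le d(q)<2^{r+1}$, sorted by $x$-coordinate. We color each $Y_r$ separately, in four steps.

\begin{enumerate}
\item Divide $Y_r$ into \emph{windows} of ten consecutive points. The last window may be shorter.

\item In each window $J$, mark at most four points, as follows. Among the members of $\F$ whose core meets $J$, if there are any, choose $W^-$ with the least value of $a_W$ and $W^+$ with the greatest. Mark a point $p^-\in J\cap\core(W^-)$ and a point $p^+\in J\cap\core(W^+)$. Do the same for $\G$.

\item A window of ten points consists of five pairs of consecutive points, so one of these pairs has no marked point. In each such window, cut the sequence $Y_r$ between the two points of one unmarked pair. The cuts divide $Y_r$ into \emph{blocks}.

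\item Color each block $q_1,\dots,q_s$. If $s\le2$, use any colors. Otherwise let $C_l$ be the class that contains the slope of the segment $q_lq_{l+1}$. An \emph{inner} point $q_l$, where $1<l<s$, is colored
\[
\begin{array}{ll}
\text{red} & \text{if } C_{l-1}>C_l,\\
\text{blue} & \text{if } C_{l-1}<C_l,\\
\text{blue} & \text{if } C_{l-1}=C_l \text{ and this class contains a slope of } g,\\
\text{red} & \text{if } C_{l-1}=C_l \text{ and this class contains no slope of } g.
\end{array}
\]
Finally, $q_1$ gets the color opposite to that of $q_2$, and $q_s$ gets the color opposite to that of $q_{s-1}$.
\end{enumerate}

The analysis rests on two claims. The first shows that a member of $\F$ or $\G$ contains many marked points. The second shows that a marked point usually brings a point of the right color with it.

\begin{claim}
\label{cl:marks}
Let $U\in\F\cup\G$. Among the windows of $Y_r$ that meet $\core(U)$, all but at most one have a marked point in $U$.
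\end{claim}

By symmetry let $U\in\F$, and let $J$ be a window that meets $\core(U)$. Then $a_{W^-}\le a_U\le a_{W^+}$. If neither $p^-$ nor $p^+$ is in $U$, Lemma \ref{lem:cross} gives $x(p^-)<\mu_U<x(p^+)$. The windows of $Y_r$ span disjoint $x$-intervals, so this happens for at most one of them. This proves Claim \ref{cl:marks}.

\medskip
The \emph{boundary} of $U\in\F\cup\G$ is the translated profile that defines $U$. We say that $U$ is \emph{clean} on a block if all slopes of its boundary over the $x$-interval spanned by the block lie in one class. The slope of the boundary is monotone, so it changes class at most $2|T|$ times. Hence $U$ is clean on all but at most $2|T|$ blocks of $Y_r$.

\begin{claim}
\label{cl:block}
Suppose that $U$ is clean on a block and contains one of its inner points. If $U\in\F$, then $U$ contains a red point of the block. If $U\in\G$, then $U$ contains a blue point of the block.
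\end{claim}

Let $q_i,\dots,q_j$ be a maximal run of consecutive points of the block that lie in $U$ and include an inner point. If $i=1$, the run contains $q_1$ and $q_2$, which have different colors, and we are done. The case $j=s$ is similar. So assume that the run consists of inner points, and hence that $q_{i-1},q_{j+1}\notin U$. Let $C$ be the class containing the slopes of the boundary over the block. Since $C$ is an interval, it also contains the slope of every chord of that part of the boundary.

Suppose that $U\in\F$. The point $q_{i-1}$ is strictly below the boundary, and $q_i$ is on or above it. So the slope of $q_{i-1}q_i$ is strictly greater than some element of $C$, and $C_{i-1}\ge C$. In the same way $C_j\le C$. If $C_{l-1}>C_l$ for some $l$ with $i\le l\le j$, then $q_l$ is red. Otherwise $C_{i-1}=\dots=C_j=C$. In this case $C$ has more than one element, because the slope of $q_{i-1}q_i$ lies in $C$ and exceeds an element of $C$. So $C$ is a component of $\R\setminus T$. It contains a slope of $f$, and thus by (C2) no slope of $g$. Therefore $q_i$ is red.

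Suppose that $U\in\G$. Now $q_{i-1}$ and $q_{j+1}$ are strictly above the boundary, so $C_{i-1}\le C\le C_j$. If $C_{l-1}<C_l$ for some $l$ with $i\le l\le j$, then $q_l$ is blue. Otherwise all these classes equal $C$, which contains a slope of $g$, and $q_i$ is blue. This proves Claim \ref{cl:block}.

\medskip
It remains to count. Fix $U\in\F$, and let $N_r=|\core(U)\cap Y_r|$. The core meets at least $N_r/10$ windows of $Y_r$. By Claim \ref{cl:marks}, at least $N_r/10-1$ windows have a marked point in $U$. No marked point is next to a cut. So every marked point is an inner point of its block, unless it is the first or last point of $Y_r$. Each block meets at most two windows, because every window of ten points contains a cut. Hence $U$ contains an inner point of at least $(N_r/10-3)/2$ blocks. We discard the blocks on which $U$ is not clean and apply Claim \ref{cl:block} to the rest. This shows that $U$ contains at least
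\[
\frac{N_r}{20}-2|T|-\frac32
\]
red points of $Y_r$, each of duration at least $2^r$. The core has load at least $M/2$, so $\sum_r2^rN_r\ge M/4$. Also $\sum_r2^r<2D$. The red load of $U$ is therefore at least
\[
\frac{M}{80}-(4|T|+3)D\ \ge\ \frac M{80}-(8\kappa+11)D\ \ge\ \frac M{80}-20\kappa D\ \ge\ \frac M{160}.
\]
The same count bounds the blue load of each member of $\G$.
\end{proof}

\subsection{Combining the Families}

\begin{proof}[Proof of Theorem \ref{thm:sensor}(a)]
Let $M=L/41^2$. Assign each target to a cell in which it has load at least $M$. Different cells contain different points of $S$, so we can treat them separately. Fix a cell, let $Y$ be its point set, and let $\F_1,\dots,\F_{20}$ be the families of Lemma \ref{lem:cells}, keeping only the targets assigned to this cell. Put $M_j=M/160^{j-1}$. The hypothesis $L\ge\alpha\kappa D$ says that $M_{19}\ge3200\,\kappa D$.

We show by induction on $j\le20$ that $Y$ has a partition into sets $X_1,\dots,X_j$ such that, for each $i\le j$, every member of $\F_i$ has load at least $M_j$ in $X_i$. For $j=1$ take $X_1=Y$.

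Suppose that we have such a partition for some $j\le19$. Every member of $\F_{j+1}$ has load at least $M/j\ge M_j$ in one of the parts, and we assign it to such a part. For each $i\le j$, apply Lemma \ref{lem:share} on the point set $X_i$ with parameter $M_j$. The first family is $\F_i$, and the second consists of the members of $\F_{j+1}$ assigned to $X_i$; both are restricted to $X_i$. Keep the red points in $X_i$, and move the blue points to a new part $X_{j+1}$. The new partition has the required property with $M_{j+1}=M_j/160$.

Each $\F_i$ is an upper family in some coordinate system. So Lemma \ref{lem:one} gives a schedule of $X_i$ that serves the members of $\F_i$ for at least $M_{20}/10\ge L/\alpha$ steps. The sets $X_i$ are disjoint, and so these schedules together form the required schedule. For a fixed polygon, every step takes polynomial time in the real RAM model.
\end{proof}

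\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard the translates as sensors of duration $1$. For each sub-collection of size at least $k$ that is the set of all translates containing some point, put one such point into the universe. The universe is finite, and for a fixed polygon it can be read off from the arrangement in polynomial time. The load is at least $k\ge\alpha\kappa$, so Theorem \ref{thm:sensor}(a) gives a schedule of duration at least $k/\alpha$. The sensors active at the times $1,\dots,\lceil k/\alpha\rceil$ form disjoint covers. Add the remaining translates to any one of them.
\end{proof}

\subsection{Implication for Sensors of Long Duration}

\begin{proof}[Proof of Theorem \ref{thm:sensor}(b)]
Call a sensor \emph{long} if its duration exceeds $L/(\alpha\kappa)$, and start all long sensors at time $1$. This takes care of the points of the universe that they cover. Every other point receives its entire load from sensors that are not long. These points and sensors form an instance that satisfies the hypothesis of part (a), so we can keep these points covered for at least $L/\alpha$ steps.
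\end{proof}

\section{Coverings That Do Not Decompose}
\label{sec:lower}

We now prove Theorem \ref{thm:lower}, again in dual form. We need a finite point set and finitely many translates of $-P$, each containing at least $m$ of the points, such that every $2$-coloring of the points leaves one of the translates monochromatic. Let $K$ be a convex body with $\kappa(K)=\infty$. For part (a) we take $K=-P$, and for part (b) we take a disk.

\paragraph{Choosing a Direction.}
Say that a point $v\in K$ \emph{handles} a direction if $v$ lies on one of the two supporting lines with that direction. Suppose that every direction had, on each of its two sides, a closed one-sided neighborhood handled by a single point. Then by compactness $K$ would have a finite corner set. So, after a rotation and possibly a reflection, there is no $\sigma>0$ for which a single point handles all slopes in $[0,\sigma]$.

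Let $A$ be the rightmost of the lowest points of $K$, and let $B$ be the leftmost of its highest points. Put
\[
R=K-A,\qquad R'=B-K,\qquad e=B-A .
\]
Both $R$ and $R'$ lie in the halfplane $y\ge0$ and contain $e$. The origin is the rightmost point of each of them on the $x$-axis.

\begin{lemma}
\label{lem:step}
There are arbitrarily short vectors $a,b$, together with boundary points $c$ of $R$ and $c'$ of $R'$, such that
\begin{enumerate}
\item[(i)] $a$ is an interior point of $\conv\{0,c,e\}$, and $b$ is an interior point of $\conv\{0,c',e\}$;
\item[(ii)] none of $a+b$, $-a$, $-b$, $-a-b$ lies in $R\cup R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma>0$ let $\varphi(x,y)=y-\sigma x$, and let $c$ and $c'$ minimize $\varphi$ over $R$ and $R'$, respectively. We have $\varphi(c)<0$, since otherwise $A$ would handle all slopes in $[0,\sigma]$. So $c$ is not on the $x$-axis, and $0<y(c)<\sigma x(c)$. As $\sigma\to0$, every limit point of $c$ is a point of $R$ with $y=0$ and $x\ge0$. Hence $c\to0$. The same statements hold for $c'$, with $B$ in place of $A$.

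Now $\varphi(c+c')$ is smaller than both $\varphi(c)$ and $\varphi(c')$, so $c+c'\notin R\cup R'$. The points $-c$, $-c'$ and $-c-c'$ are strictly below the $x$-axis. For small $\sigma$ the two triangles in (i) are non-degenerate, because $y(e)>0$ and $\varphi(e)>0$. It suffices to take $a$ and $b$ inside these triangles and close enough to $c$ and $c'$.
\end{proof}

\paragraph{The Tree.}
Let $\ell=2m-1$ and $\varepsilon_0=y(e)$. For $j=1,\dots,\ell$ in turn, use Lemma \ref{lem:step} to choose $a_j,b_j,c_j,c_j'$ with $|a_j|,|b_j|<\varepsilon_{j-1}/4$. Then choose $0<\varepsilon_j\le\varepsilon_{j-1}/2$ so small that (i) and (ii) remain true when any of the six vectors $a_j$, $b_j$, $a_j+b_j$, $-a_j$, $-b_j$, $-a_j-b_j$ is moved by at most $\varepsilon_j$.

Draw a complete binary tree of depth $\ell$ as follows. The root is at the origin. A node $z$ of depth $j-1$ has its left child at $z-a_j$ and its right child at $z+b_j$. Every descendant of a node of depth $j$ is then at distance less than $\varepsilon_j/2$ from that node. Our point set consists of the non-leaf nodes.

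Let $Z$ be the set of the points $A$, $B$, $A+c_j$ and $B-c_j'$ for $1\le j\le\ell$. It consists of at most $2\ell+2=4m$ boundary points of $K$. Let $K'$ be any convex body with $Z\subseteq K'\subseteq K$. For every $j$,
\begin{equation}
\label{eq:sandwich}
\conv\{0,c_j,e\}\subseteq K'-A\subseteq R,\qquad \conv\{0,c'_j,e\}\subseteq B-K'\subseteq R'.
\end{equation}

\begin{lemma}
\label{lem:tree}
Let $w$ be a leaf. The non-leaf nodes in $w+K'-A$ are exactly those at which the path from the root to $w$ turns left. The non-leaf nodes in $w+K'-B$ are exactly those at which it turns right. No non-leaf node is on the boundary of either translate.
\end{lemma}

\begin{proof}
Let $q$ be a non-leaf node, and let the deepest node common to the root paths of $q$ and $w$ have depth $j-1$. Up to an error of less than $\varepsilon_j$, the vector $q-w$ equals
\[
\begin{array}{ll}
a_j & \text{if the path to $w$ turns left at $q$},\\
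-b_j & \text{if the path to $w$ turns right at $q$},\\
\pm(a_j+b_j) & \text{if $q$ is not on the path to $w$}.
\end{array}
\]
The node $q$ lies in the first translate exactly when $q-w\in K'-A$, and in the second exactly when $w-q\in B-K'$. The lemma follows from \eqref{eq:sandwich} and the choice of $\varepsilon_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The path to a leaf $w$ makes $2m-1$ turns, so exactly one of the two translates in Lemma \ref{lem:tree} contains at least $m$ of our points. Call it $E_w$. Given a red-blue coloring, walk down from the root, turning left at red nodes and right at blue nodes. For the leaf $w$ that we reach, $E_w$ is monochromatic. Hence $m_2(-K')>m$.

For part (a), take $K'=K$ and let $m$ be arbitrary. For part (b), $K$ is a disk and $|Z|\le4m\le n$. Take for $K'$ an inscribed $n$-gon whose vertices include $Z$.
\end{proof}

\appendix
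\section{Coverings of the Whole Plane}
\label{app:plane}

Here we show that our upper and lower bounds also hold when a possibly infinite collection of translates of the interior of $P$ covers every point of the plane $k$ times, and is to be split into coverings of the plane.

\paragraph{Upper Bound.}
Theorem \ref{thm:main} holds for finite collections of open translates. Indeed, its proof involves only finitely many incidences, and these are unchanged when the interior of $P$ is replaced by a slightly smaller closed homothet.

Now consider a $k$-fold covering of the plane by open translates, with $k\ge\alpha\kappa(P)$. Each closed unit square of the integer grid is covered $k$ times by finitely many translates that meet it. Keeping only these, we obtain a $k$-fold covering in which every point lies in finitely many members. We want to color its members with $\lceil k/\alpha\rceil$ colors so that every point sees all colors. The condition at one point involves finitely many members. By the finite version, any finite number of these conditions can be met simultaneously. By Tychonoff's theorem, all of them can be met.

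\paragraph{Lower Bound.}
We use the following lemma of Pach and P\'alv\"olgyi \cite[Section 4]{pp16}. Let $C$ be the interior of a convex body that has a unique topmost and a unique bottommost point. A finite collection of translates of $C$ is \emph{exposed} if the topmost and bottommost points of each member lie outside the closures of all other members. The lemma states that the union of an exposed collection contains no translate of $C$ other than its members.

We check that the interiors of the sets $E_w$ of Section \ref{sec:lower} are exposed. The copies of $A$ and $B$ on $E_w$ are among the points $w-e$, $w$, $w+e$. For another leaf $w'$, the set $E_{w'}-w'$ is contained in $R$ or in $R-e=-R'$. The vector $\delta=w-w'$ is within $\varepsilon_j$ of $\pm(a_j+b_j)$ for some $j$, so $\delta\notin R\cup(R-e)$. This also gives $\delta+e\notin R$ and $\delta-e\notin R-e$. Since $|\delta|<y(e)$, the point $\delta+e$ is above $R-e$ and the point $\delta-e$ is below $R$. So $E_{w'}$ contains none of $w-e$, $w$, $w+e$.

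In part (b) of Theorem \ref{thm:lower}, $A$ and $B$ are the unique bottommost and topmost points of $K'$, and the collection is exposed. In part (a), $K'=K$ may have a horizontal side. For all but countably many $\sigma>0$, the two supporting lines of slope $\sigma$ touch $K$ in single points. By the proof of Lemma \ref{lem:step}, these points tend to $A$ and $B$ as $\sigma\to0$. So the collection is exposed after a sufficiently small rotation of the axes.

Write $E_w=K'+u_w$, and let $X$ be the set of the points $u_w$. The translates of the interior of $-K'$ by the non-leaf nodes cover $X$ at least $m$ times, and they cannot be split into two covers of $X$. For each point $z\notin X$, the cited lemma gives a point $q_z$ that is in the interior of $K'+z$ but in the interior of no $E_w$. The interior of $q_z-K'$ then contains $z$ and misses $X$. Adding $m$ copies of it for every $z\notin X$ gives an $m$-fold covering of the plane that cannot be split into two coverings.

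\end{document}
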